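\documentclass[leqno,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\mathfrak f}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\bW}{\overleftarrow{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Exact Constant and a Universal Amplitude Relation\\
at the Transition of the Directed Polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

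\begin{document}
\maketitle

\begin{abstract}
We consider the directed polymer in an i.i.d.\ environment on $\Z^d$, $d\ge3$,
near its critical point $\beta_c$. Lacoin proved that the free energy $\f$
vanishes there faster than any power. We show that a single constant $\kappa$
governs both sides of the transition. The integrability exponent of the
partition function satisfies $p^*(\beta_c-\delta)-1-\frac2d\sim\kappa\sqrt\delta$,
and $\log|\f(\beta_c+\delta)|\sim-4\pi/(d\kappa\sqrt\delta)$. The product of
these quantities thus tends to $-4\pi/d$, whatever the environment. We also
find the exact end of the weak disorder window and the scaling function of the
moment Lyapunov exponents.
\end{abstract}

\section{Introduction}

We consider a simple random walk $S$ on $\Z^d$, $d\ge3$, with expectation $E$,
in an i.i.d.\ environment $(\omega_{n,x})$ of law $\P$. We assume that
$\lambda(\beta):=\log\E e^{\beta\omega}$ is finite for every real $\beta$. The
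normalized partition function of the directed polymer is the positive martingale
\[
W_n=W_n^\beta:=E\Big[\prod_{i=1}^n e^{\beta\omega_{i,S_i}-\lambda(\beta)}\Big].
\]
The free energy $\f(\beta):=\lim_n\frac1n\E\log W_n=\sup_n\frac1n\E\log W_n$ is
continuous and nonincreasing in $\beta\ge0$ \cite{CSY,CY}. Hence there is
$\beta_c$ such that $\f(\beta)<0$ exactly when $\beta>\beta_c$. We assume
throughout that $\beta_c<\infty$, which holds for instance if $\omega$ is
unbounded above.

The second moment of $W_n$ is bounded below an explicit value $\beta_2>0$ and
grows exponentially above it. It is known that $\beta_c>\beta_2$: see
\cite{BS,BT} and \cite[Theorem B]{JL1}. The transition must therefore be studied
through smaller moments. We put
\[
M_n(p):=\E W_n^p,\qquad F(p,\beta):=\lim_n\tfrac1n\log M_n(p),\qquad
p^*(\beta):=\sup\{p:\sup_nM_n(p)<\infty\},
\]
and $q:=1+\frac2d$.

\begin{theorem}[Junk and Lacoin \cite{JL1,JL2,JL3}; Lacoin \cite{L25}]
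We have $p^*(\beta_c)=q$, and $\f(\beta_c+\delta)=o(\delta^k)$ as
$\delta\downarrow0$ for every $k$.
\end{theorem}

Lacoin \cite{L25} asks for the asymptotics of $\f$ near $\beta_c$, and suggests
the form $\exp(-\delta^{-\gamma(d)+o(1)})$ with an unknown $\gamma(d)$. He also
asks at what exact speed $\beta_n$ may approach $\beta_c$ before
$W_n^{\beta_n}$ leaves weak disorder. The physics predictions, reviewed in
\cite{L25}, disagree with each other; see \cite{MN} for a recent heuristic
discussion. In dimension $2$, where $\beta_c=0$, the free energy is known up to
a constant factor \cite{BN}.

Our main result identifies the leading constant, and ties it to the behaviour of
the model on the other side of $\beta_c$.

\begin{theorem}\label{main}
There is $\kappa\in(0,\infty)$, depending on $d$ and on the law of $\omega$,
such that as $\delta\downarrow0$,
\[
p^*(\beta_c-\delta)-q\sim\kappa\sqrt\delta,\qquad
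\log|\f(\beta_c+\delta)|\sim-\frac{4\pi}{d\,\kappa\sqrt\delta}.
\]
In particular, for every environment,
\[
\lim_{\delta\downarrow0}\big(p^*(\beta_c-\delta)-q\big)\log|\f(\beta_c+\delta)|
=-\frac{4\pi}d.
\]
\end{theorem}

The proof also gives the next two statements, with the same $\kappa$.

\begin{proposition}[critical window]\label{window}
Let $\alpha_c:=(4\pi/(d\kappa))^2$ and $\beta_n:=\beta_c+\alpha/\log^2n$. If
$0<\alpha<\alpha_c$, then $W_n^{\beta_n}$ is bounded in $L^p$ for every $p<q$.
If $\alpha>\alpha_c$, then $W_n^{\beta_n}\to0$ in probability.
\end{proposition}

\begin{proposition}[growth of moments]\label{lyap}
For every $u\in\R$, with $\operatorname{arccot}u\in(0,\pi)$,
\[
\log F(q+u\kappa\sqrt\delta,\beta_c+\delta)\sim
-\frac{4\operatorname{arccot}u}{d\,\kappa\sqrt\delta}.
\]
In particular $F(q,\beta)=|\f(\beta)|^{1/2+o(1)}$ as $\beta\downarrow\beta_c$.
\end{proposition}

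We obtain an equivalent of $\log|\f|$, not of $\f$, and we do not treat the case
$\alpha=\alpha_c$. Like $\beta_c$, the constant $\kappa$ is not explicit.

\subsection{About the method}

Our argument resembles the scheme by which Jaffuel \cite{Jaf} found the critical barrier of
the branching random walk with absorption. He tilts by the critical exponent,
adds a second barrier to the absorbing one, and splits the population according
to this second barrier. First moments then lead to a scale invariant
differential equation, and the critical constant is read from the lifetime of
its solution.

Our individuals are the high peaks of the partition function. The position of a
peak is the logarithm of its mass, the tilt is by the exponent $q$, and the time
is $\ell=\frac d2\log n$. After $n$ steps, a peak of mass smaller than $e^\ell$
has dissolved in the background: this is the absorbing barrier. We place the
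second barrier at a distance of order $\sqrt\ell$ above it. The peaks below the
second barrier carry little tilted mass. Those above it are so rare that their
contribution is given by first moments.

Unlike in \cite{Jaf}, the steps of an individual are drawn from the population
itself, because a peak can feed a later one. So Mogul'skii's estimate is
replaced by the equation
\begin{equation}\label{DR}
\partial_\ell\mu=\partial_x\mu+\tfrac12\,\mu*\mu,\qquad x>0 .
\end{equation}
Derrida and Retaux \cite{DR} derived \eqref{DR} for a toy model of depinning and
found its exponential solutions, which follow the Kosterlitz flow \cite{Kos};
see also \cite{CDDS}. Our use of its first and third moments comes from the
rigorous work on that model \cite{CEGM,CDDHLS}. The link between such an
equation and a linear second order equation is classical in inverse spectral
theory \cite{Sim}. Lemma \ref{tails} is a finite time version of the
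localization and multiplicativity arguments of Junk and Lacoin
\cite{JL1,JL2,JL3}. Lemma \ref{test} combines their test event with the coarse
graining of \cite{L10,BCT}.

\medskip
Section \ref{sec_prel} collects our tools. Section \ref{sec_fv} bounds the free
energy in terms of finite volume quantities. In Section \ref{sec_peaks} we show
that the high peaks approximately obey \eqref{DR}. Section \ref{sec_eq}
identifies the solution that they follow, and Section \ref{sec_const} completes
the proofs. Appendix \ref{app} contains a convexity lemma.

\section{Some preliminaries}\label{sec_prel}

\subsection{Notation and standard facts}

Let $\theta:=d/2$, so that $\theta q=1+\theta$, and let $b:=(1+q)/2$. Positive
constants $c,C$ may change from line to line. Unless we say otherwise, they are
uniform for $p\in[b,\frac74]$ and for $\beta$ in a fixed compact neighbourhood
of $\beta_c$ contained in $(\beta_2,\infty)$. The same goes for the constants in
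$\asymp$ and $O(\cdot)$. We write $\ell(t):=\theta\log t$ and
$T_\ell:=\lceil e^{\ell/\theta}\rceil$.

A \emph{site} is a point $z=(n,x)$ with $n+|x|_1$ even. Its weight is
$X_z:=e^{\beta\omega_z-\lambda(\beta)}$, and $\zeta_z:=X_z-1$. We put
$G(z):=P(S_n=x)$ if $n\ge1$, and $G(z):=0$ otherwise. A time interval also
denotes the slab of sites that it defines. For a set $A$ of sites, we set the
weights outside $A$ to $1$ and define three partition functions: $W_A^z$ for the
walk leaving $z$, $\bW_A^z$ for the time reversed walk, and $Z_A(z,z')$ for the
paths from $z$ to $z'$. The weights of $z$ and $z'$ are not counted. Expanding
in the variables $\zeta$ gives
\begin{equation}\label{expand}
W_A^z-1=\sum_{z'\in A}G(z'-z)\zeta_{z'}W_A^{z'}=\sum_{z'\in A}Z_A(z,z')\zeta_{z'}.
\end{equation}
The first sum is a martingale backward in time, the second one forward in time.
We write $W_{r,t}:=W^0_{(r,t]}$ and $Z_r(z):=Z_{(r,\infty)}(0,z)$.

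\begin{fact}[random walk, see \cite{HS,LL}]\label{rw}
For sites with $n\ge1$ and $|x|_1\le n$, we have
$cn^{-\theta}e^{-C|x|^2/n}\le G(n,x)\le Cn^{-\theta}e^{-c|x|^2/n}$. If the site
moves by at most $R\le\sqrt n/2$ in space and $R^2$ in time, then $G$ changes by
at most $R/\sqrt n$ times such an upper bound. Moreover
$\sum_xG(n,x)^q=c_G/n+O(n^{-3/2})$ for some $c_G>0$.
\end{fact}

Consequently, for every large enough integer $C_1$ there is $c>0$ such that
\begin{equation}\label{dom}
G(C_1t,\cdot)\ge c\,G(t,\cdot-x)\quad\text{if $|x|_\infty\le2\sqrt t$ and
$((C_1-1)t,x)$ is a site.}
\end{equation}

\begin{fact}[convexity]\label{cvx}
The expectation of a function which is convex in each weight is nondecreasing in
$\beta$, and does not increase when some weights are set to $1$. We have
$M_{s+t}(p)\le M_s(p)M_t(p)$. The set function $A\mapsto\E(W^0_A)^p-1$ is
superadditive over disjoint sets.
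\end{fact}

Monotonicity in $\beta$ follows from \eqref{kernel}, and the next two assertions
from Jensen's inequality. The last one follows from the convexity of
$Y\mapsto\E Y^p-(\E Y)^p$ \cite{LO}.

\begin{fact}[Burkholder--Gundy \cite{BG}, von Bahr--Esseen \cite{BE}]\label{bg}
Let $\Phi(x)=|x|^p$, or $\Phi(x)=\min(|x|^p,u^{p-b}|x|^b)$ with $u>0$. If
$(a_z)$ is predictable for some ordering of the sites, then
$\E\Phi(\sum a_z\zeta_z)\asymp\E\Phi((\sum a_z^2)^{1/2})$. For any martingale
differences $(d_i)$, we have $\E|\sum d_i|^p\le2\sum\E|d_i|^p$.
\end{fact}

Note that $\Phi$ is comparable to a convex function and that $\Phi(\sqrt\cdot)$
is concave.

\subsection{Tails of the partition function}

Let $\phi(x):=x^2$ for $|x|\le1$ and $\phi(x):=2|x|-1$ otherwise. For
$0\le r<t$ and $u\ge1$, set
\[
H_{r,t}(u):=\E\phi\Big(\frac{W_{r,t}-1}u\Big),\qquad
\rho_{r,t}(u):=\P\Big(\max_{z\in(r,t]}Z_r(z)\ge u\Big).
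\]

\begin{lemma}\label{tails}
For $u,v\ge1$ we have:

(i) $H_{r,t}(uv)\le CH_{r,t}(u)H_{0,t-r}(v)$;

(ii) $\rho_{r,t}(2u)\le H_{r,t}(u)\le C\rho_{r,C(t+\log u)}(u)$;

(iii) $\rho_{r,t+t'}(uv)\ge c\rho_{r,t}(u)\rho_{0,t'}(v)$.
\end{lemma}

\begin{proof}
Put $Y_n:=W_{r,n}$ and $\tau:=\inf\{n:Y_n\ge2u\}$. For $n>r$ let
$I_n:=\sum_xZ_r(n,x)^2\le Y_{n-1}^2$, and let
$E_m:=\sum_{r<n\le m}\E[I_n;\tau\ge n]$. Then
$\E(Y_{\tau\wedge m}-1)^2=E_m\E\zeta^2$, so that $\E[Y_\tau^2;\tau\le m]\le CE_m$.
On $\{\tau\ge n\}$, the conditional fourth moment of $Y_n-Y_{n-1}$ is at most
$CI_n^2\le Cu^2I_n$. Hence, for $K\ge4$,
\begin{equation}\label{over}
\E[Y_\tau^2;\tau\le m,\,Y_\tau>Ku]\le CK^{-2}E_m.
\end{equation}
Taking $K$ large, we get $H_{r,t}(u)\ge\E\phi((Y_{\tau\wedge t}-1)/u)\ge cE_t/u^2$.
Given the past at time $\tau$, the ratio $Y_t/Y_\tau$ is a mixture of copies of
$W_{t-\tau}$. Since $\phi$ is convex and $\phi(kx)\le k^2\phi(x)$ for $k\ge1$,
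\[
H_{r,t}(uv)\le CE_tu^{-2}\big(v^{-2}+H_{0,t-r}(v)\big).
\]
As $cv^{-2}\le H_{0,t-r}(v)\le4$, this proves (i), and also
$H_{r,t}(u)\asymp E_t/u^2$.

The first half of (ii) is Doob's inequality. Since $\beta>\beta_2$, we can fix
$k$ such that $\sum_x\E Z_0(k,x)^2\ge2$. Given the weights before time $n$, the
mean of $I_{n+k}$ is then at least $2I_n$, and that of $I_{n+1}$ is at most
$CI_n$. Multiplying by $1_{\{\tau\ge n\}}$ and summing, we obtain
\[
2E_m\le E_{m+k}+C\E[I_{\tau+1};\tau<m+k].
\]
We have $(2t+1)^{-d}\le E_t$ and $E_m\le4u^2m$. So some $m\in[t,C(t+\log u)]$
satisfies $E_{m+k}\le\frac32E_m$, and then
$E_{m+k}\le C\E[I_{\tau+1};\tau<m+k]$. Now
$I_{\tau+1}\le Y_\tau\max_xZ_r(\tau+1,x)\le Y_\tau^2$. By \eqref{over}, the
event where $Y_\tau>Ku$, or where this maximum is below $u/K$, contributes at
most $CE_{m+k}/K$. For $K$ large we conclude that
$H_{r,t}(u)\le C\rho_{r,m+k}(u/K)$. Replacing $u$ by $Ku$ gives (ii).

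For (iii), take the first site $z$ with $Z_r(z)\ge u$, require $X_z\ge1$, and
keep only the paths through $z$.
\end{proof}

For integers $j\ge0$ we define
\[
U_t:=W_{t,2t}-1,\quad V(t):=\E\phi(U_t),\quad
h_j^p(t):=e^{pj}H_{0,t}(e^j),\quad v_j^p(t):=e^{pj}H_{t,2t}(e^j).
\]
Whenever $V(t)$ appears, $t$ is assumed to exceed a large constant. Since
$\sum_je^{pj}\phi(xe^{-j})\asymp\min(x^2,|x|^p)$, we have
$M_t(p)\asymp\sum_jh_j^p(t)$ and $\E W_{t,2t}^p-1\asymp\sum_jv_j^p(t)$. By Lemma
\ref{tails}(i),
\begin{equation}\label{sub}
h^p_{i+j}\le C_*h^p_ih^p_j,\qquad v_j^p\le C_*Vh_j^p,\qquad
\E|U_t|^p\le V(t)^{p/2}+CV(t)M_t(p).
\end{equation}
The bound $\E W_t^2\le e^{Ct}$ gives $h_j^p(t)\le e^{-j/8}$ for $j\ge C_0t$. Fix
a positive $c_1\le1/(2C_*)$ which is smaller than all the $h_0^p(t)$, and set
\[
a_p(t):=\min\{j\ge1:h_j^p(t)\le c_1\}.
\]
This is nondecreasing in $t$, and at most $C_0t$ if $C_0$ is chosen large.

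\begin{corollary}\label{cor}
There are constants $K_0,C_2$ with the following properties, where $a=a_p(t)$.

(a) We have $h_{j+a}^p(t)\le\frac12h_j^p(t)$, $M_t(p)\ge ca$, and
$M_t(p+\frac1{8a})\le CM_t(p)$.

(b) If $h_j^p(t)\ge K_0$ for some $j$, then
$\rho_{0,Ckt}(e^{kj})\ge e^{k-pkj}$ and $M_{Ckt}(p)\ge e^k$ for all $k\ge1$.
Otherwise $h_j^p(t)\le C2^{-j/a}$ for all $j$, and $M_t(p)\asymp a$.

(c) We have $V(t)M_{t'}(p)\le C\E W_{t,Ct'}^p$ for $t'\ge t$, and
$v_j^p(C_2t)\ge cV(t)h_j^p(t)$ for $j\le C_0t$.
\end{corollary}

\begin{proof}
Part (a) and the second half of (b) follow from \eqref{sub}. In the first half
of (b) we have $j\le C_0t$, so it follows from Lemma \ref{tails}(ii), (iii) and
Doob's inequality. The same lemma gives, for $t'\ge t$, $j\le C_0t'$ and
$1\le K\le e^{t'}$,
\begin{equation}\label{super}
\rho_{t,Ct'}(Ke^j)\ge cK^{-2}V(t)H_{0,t'}(e^j).
\end{equation}
Multiplying by $e^{pj}$ and summing proves the first half of (c). By
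\eqref{dom}, $\rho_{C_2t,2C_2t}(2e^j)\ge\rho_{t,C_2t}(2e^j/c)$, which gives the
second half.
\end{proof}

\begin{lemma}\label{scales}
(i) For $1\le r<t$, we have $M_{r+t}(p)\ge cM_r(p)\,\E W_{r,t}^p$.

(ii) If $C_2$ is large enough, $T\ge C_2t$ and
$j:=\lfloor\ell(T)-\ell(t)\rfloor\le C_0t$, then
$V(T)\ge c\min(1,V(t)h_j^q(t))$.
\end{lemma}

\begin{proof}
(i) With $A=(r,r+t]$, we have
$W_{r+t}-W_A^0=\sum_{z\in(0,r]}Z_0(z)\zeta_zW_A^z$. By Fact \ref{bg} and the
concavity of $x^{p/2}$,
\[
M_{r+t}(p)\ge c\,\E\Big(\sum_{z\in(0,r]}Z_0(z)^2\Big)^{p/2}\min_{z\in(0,r]}\E(W_A^z)^p.
\]
The first expectation is at least $cM_r(p)$, and the minimum is at least
$\E W_{r,t}^p$.

(ii) We may assume that $V(T)$ is small. Cut $(T,2T]$ into periods of length
$C_2t$, and set the weights to $1$ during the first $C_1t$ steps of each period.
Let $Y_m$ be the resulting partition function after $m$ periods. Then
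$\E(Y_m-4)_+\le\E\phi(Y_m-1)\le V(T)$. With probability at least $\frac12$, at
the start of a given period the total mass is at most $2$ and the mass within
distance $C\sqrt T$ of the origin is at least $\frac14$.

On this event, cover that region with $n\asymp e^j$ cubes of side $\sqrt t$,
carrying masses $m_i$. By \eqref{dom}, the mass at the end of the period is at
least $\sum_icm_iY^{(i)}$, where each $Y^{(i)}$ is a copy of
$Y:=W_{t,(C_2-C_1+1)t}$ independent of the past. The function $(x-4)_+$ is
superadditive and convex. So the conditional mean increment of the submartingale
$(Y_m-4)_+$ is at least
\[
\sum_i\E(cm_iY-4)_+\ge n\,\E\Big(\frac{cY}{4n}-4\Big)_+\ge ce^jV(t)H_{0,t}(e^j),
\]
by Doob's inequality and \eqref{super}. There are at least $ce^{j/\theta}$
periods, and $1+1/\theta=q$.
\end{proof}

\section{Finite volume bounds for the free energy}\label{sec_fv}

\subsection{Upper bound}

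\begin{lemma}\label{upper}
For $T\ge2$, we have $|\f|\le CM_T(p)^{1/(p-1)}(\log T)/T$.
\end{lemma}

\begin{proof}
Let $\tau_0:=0$, and let $\tau_{k+1}$ be the first time after $\tau_k$ at which
$W\le\frac12W_{\tau_k}$. Optional stopping and H\"older's inequality give, given
the past at time $\tau_k$,
\[
1\le\tfrac12+M_T(p)^{1/p}\,\P(\tau_{k+1}>\tau_k+T)^{1-1/p}.
\]
So the number $\cN$ of indices $k\ge0$ with $\tau_k\le T$ has $L^2$ norm at most
$CM_T(p)^{1/(p-1)}$. Let $R:=\max_{n\le T}\log_+(W_{n-1}/W_n)$. Since
$\E[W_{n-1}/W_n]\le\E[1/X]$, we have $\|R\|_2\le C\log T$. Finally
$-\log W_T\le\cN(R+\log2)$ and $\f\ge\frac1T\E\log W_T$.
\end{proof}

\begin{lemma}\label{crude}
There is $c_2>0$ such that, if $\ell=\ell(t)$ is large and
$M_t(q)<c_2\ell/\log\ell$, then $\f=0$.
\end{lemma}

\begin{proof}
Let $\eps:=8\log\ell/((q-1)\ell)$ and $p:=q+\eps$. If $c_2$ is small, Corollary
\ref{cor}(a) gives $M_t(p)\le\ell$. Summing over $z\in(0,t]$, we have
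\[
\sum Z_0(z)^p\le\big(t\max_{n\le t}W_n\big)^{2-p}\Big(\sum Z_0(z)^2\Big)^{p-1},
\]
whose mean is at most $Ct^{2-p}\ell$. With $r:=\lfloor t^{(q-1)/2}\rfloor$, some
slab $I=(s,s+r]\subset(0,t]$ therefore has $\sum_{z\in I}\E Z_0(z)^p\le C\ell/r$.
For $T\ge t$,
\[
W_T=W^0_{(0,T]\setminus I}+\sum_{z\in I}Z_0(z)\zeta_zW^z_{(s+r,T]}.
\]
The $p$-th moment of the sum is at most $C\ell M_T(p)/r$. That of the first term
is at most $\ell\,\E W_{r,T}^p$. By \eqref{expand},
$\E|W_{r,T}-1|^p\le CM_T(p)r^{-\theta\eps}/\eps\le C\ell^{-3}M_T(p)$. Thus
$M_T(p)\le C\ell+\frac12M_T(p)$ for all $T$, and Lemma \ref{upper} applies.
\end{proof}

\subsection{Lower bound}

Let $n_*$ be the least $n$ such that $\E\sqrt{W_{kn}}\le e^{-k}$ for all
$k\ge1$. By Jensen's inequality, $|\f|\ge2/n_*$.

\begin{lemma}\label{test}
There is $K_1$ such that, if $t$ is large, $t'>t$ and
$u^q\rho_{t,t'}(u)\ge K_1t'/t$, then $n_*\le tu^{1/\theta}$.
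\end{lemma}

\begin{proof}
Write $\rho:=\rho_{t,t'}(u)$. Cut time into periods of length
$t'':=(C_1-1)t+t'$, and let $n$ be a multiple of $2t''$. Let $Y$ be the
partition function at time $n$ for an arbitrary initial law in a box of side
$\sqrt n$ at the origin. In each period, consider the translates of the event
defining $\rho$ that start $(C_1-1)t$ steps into the period, from the points of
a grid of mesh about $\sqrt t$ within distance $R\sqrt n$ of the origin. Let
$\cN$ be the number of periods in which one of them occurs.

Under $\P$, the variable $\cN$ is a sum of $n/t''$ independent Bernoulli
variables with means at most $CR^d(n/t)^\theta\rho$. The measure
$\widetilde\P:=Y\P$ is obtained by sampling a random walk and size-biasing the
weights along it. Given the past, the translate nearest to the walk occurs with
$\widetilde\P$-probability at least $cu\rho$, by \eqref{dom} and optional
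stopping. So under $\widetilde\P$, outside an event of probability $Ce^{-cR^2}$,
$\cN$ dominates a binomial variable of mean $\bar\cN:=cu\rho n/t''$.

Choose the largest $n$ with $CR^d(n/t)^\theta\le cu/4$. Since $u\rho\le1$, we
have $u^{1/\theta}\ge K_1t'/t$. Hence, for $K_1$ large, $n>0$ and
$\bar\cN\ge cK_1/R^2$. With $\mathcal A:=\{\cN\ge\bar\cN/2\}$, Chebyshev's
inequality shows that
\[
\E\sqrt Y\le\P(\mathcal A)^{1/2}+\widetilde\P(\mathcal A^c)^{1/2}\le\epsilon
\]
for any given $\epsilon>0$, if $R$ and then $K_1$ are large. Split
$Y=\sum_{i\in\Z^d}Y_i$ according to the box of side $\sqrt n$ which contains the
endpoint. Then $\sum_i\E\sqrt{Y_i}\le\sum_i\min(\epsilon,Ce^{-c|i|^2})\le1/e$
for small $\epsilon$. We now split $W_{kn}$ according to the boxes visited at
times $n,\dots,kn$, use the subadditivity of the square root, and apply this
bound $k$ times.
\end{proof}

If $h_j^q(t)\ge K_0$, then Corollary \ref{cor}(b) and Lemma \ref{tails} give
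$\rho_{t,Ckt}(e^{kj})\ge cV(t)e^{k-qkj}$. Taking $k\asymp\log(8/V(t))$, we get
\begin{equation}\label{hbig}
h_j^q(t)\ge K_0\quad\Longrightarrow\quad\ell(n_*)\le\ell(t)+Cj\log(8/V(t)).
\end{equation}

\begin{lemma}\label{lower}
There are $K_2,a_0$ such that, if an integer $a$ satisfies $a_0\le a\le a_q(t)$
and $V(t)a^2\ge K_2$, then $\ell(n_*)\le\ell(t)+Ca$.
\end{lemma}

\begin{proof}
We choose large constants in the order $K\ge K_0$, $K_2$, $a_0$. Put
$K':=\log(2C_*K)$, $p:=q-K'/a$, $\nu:=K_2/a^2$ and $T:=T_{\ell(t)+a/2}$. For
$j<a$ we have $h_j^q(t)>c_1$, so that $M_t(p)\ge ca/K'$. For $C_2t\le r\le T$,
Lemma \ref{scales}(ii) gives $V(r)\ge c\nu$, and then Corollary \ref{cor}(c)
gives $\E W_{C_2r,2C_2r}^p-1\ge c\nu a/K'$. There are $ca$ disjoint such
intervals in $(t,T-t]$. By Fact \ref{cvx} and Lemma \ref{scales}(i),
\[
M_T(p)\ge cK_2a/K'^2.
\]
If we had $h_j^q(T)<K$ for all $j\le a$, then \eqref{sub} would give
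$h_{j+a}^p(T)\le\frac12h_j^p(T)$ and $M_T(p)\le CKa$. This is impossible for
$K_2$ large. So $h_j^q(T)\ge K$ for some $j\le a$, and $j$ is large because
$h_j^q\le4e^j$. By Lemma \ref{scales}(ii), there is $T'>T$ with
$\ell(T')\le\ell(t)+2a$ and $V(T')\ge c\min(1,c\nu K)\ge4\nu$.

We may thus start again from $(T',\lceil a/2\rceil)$, as long as
$\lceil a/2\rceil\ge a_0$. In total $\ell$ increases by at most $Ca$. At the
last step we have $V(T)\ge c$ and $h_j^q(T)\ge K_0$ with $j\le2a_0$, and we
conclude with \eqref{hbig}.
\end{proof}

\section{The evolution of the high peaks}\label{sec_peaks}

\subsection{Strategy of the estimate}

The tilted law of the peaks at time $\ell$ is the measure $\mu_\ell$ on
$(0,\infty)$ given by
\[
\la\mu_\ell,\chi\ra:=c_*\E[U^q\chi(\log U);U>1],\qquad U=U_{T_\ell},\quad
c_*:=\frac2{\theta\log2}.
\]
We write $g_k^p(\ell):=\la\mu_\ell,x^ke^{(p-q)x}\ra$ and $w:=\sqrt\ell$. We say
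that $(\ell,p)$ is \emph{regular} if $\ell$ exceeds a large constant,
$|p-q|\le(\log\ell)/\ell$, and
\[
\frac\ell{\log^2\ell}\le M_{T_\ell}(p)\le\ell\log\ell,\qquad
\frac1{\log^3\ell}\le\ell^2V(t)\le\log^3\ell\quad\text{for }T_{\ell-w}\le t\le T_\ell.
\]

\begin{proposition}\label{step}
Let $\eta:=1/(2d+5)$ and let $(\ell,p)$ be regular. Suppose that $\chi(0)=0$ and
$|\chi^{(i)}(x)|\le\ell^{-i}(1+x/\ell)^3e^{(p-q)x}$ for $i=0,1,2$. Then, for
$0\le s\le2w$,
\begin{equation}\label{RG}
\la\mu_{\ell+s}-\mu_\ell,\chi\ra=-s\la\mu_\ell,\chi'\ra
+\frac s2\la\mu_\ell*\mu_\ell,\chi\ra+O(\ell^{-3/2-\eta}).
\end{equation}
Moreover, for $0\le s\le w$ and $T=T_{\ell+s}$,
\begin{equation}\label{mom}
\sup_jh_j^p(T)<K_0,\qquad g_k^p(\ell+s)\asymp V(T)a_p(T)^{k+1}\quad(0\le k\le3).
\end{equation}
\end{proposition}

To prove it, we cut space-time into independent cells. We show that only single
cells and pairs of distant cells contribute to $U_T$, and we evaluate these
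contributions by means of the second barrier.

In this section $\ell$ is large and $p=q+\eps$ with
$|\eps|\le(\log^2\ell)/\ell$. Thus $t^{\theta\eps}\asymp e^{\eps\ell}$ whenever
$|\ell(t)-\ell|\le3w$. We write $M_t$ for $M_t(p)$, and let $N$ be the least
power of $4$ above $\exp(\log^5\ell)$.

\subsection{Splitting the partition function}

Let $r$ be a power of $4$ with $\ell-w\le\ell(r)\le\ell$. The \emph{$r$-cubes}
tile space-time by translates of $Q_0:=(0,r]\times(0,\sqrt r]^d$. We write
$|\cdot|$ for numbers of sites. For $T\ge r$, put
\[
\Gamma(r,T):=\frac{e^{-\eps\ell}}{|Q_0|}\,
\E\Big(\sum_{z\in Q_0}(W_{(0,T]}^z)^2\Big)^{p/2}\le e^{-\eps\ell}M_T.
\]
By Facts \ref{cvx} and \ref{bg}, for $A\subset(0,T]$ and any function $\varphi$,
\begin{equation}\label{BI}
\E\Big|\sum_{z\in A}\varphi(z)\zeta_zW_A^z\Big|^p\le C\min\Big(M_T\sum_z|\varphi(z)|^p,\;
e^{\eps\ell}\Gamma(r,T)\sum_Q|Q|\max_Q|\varphi|^p\Big),
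\end{equation}
where $Q$ runs over the $r$-cubes. The same holds with time reversed. We have
$G\ge cr^{-\theta}$ on the cube that follows $Q_0$. So \eqref{expand} gives,
with $J(r,T):=e^{\eps\ell}\sum_{n=r}^{2T}n^{-1-\theta\eps}$,
\begin{equation}\label{GW}
\Gamma(r,T)\le C\E|W_{r,r+T}-1|^p,\qquad\E|W_{r,T}-1|^p\le C\Gamma(r,T)J(r,T).
\end{equation}

Assume now that $\ell(r)\le\ell-w/2$, and let $t:=rN$. The \emph{blocks} $B$
tile space-time by translates of $(0,t]\times(0,N^2\sqrt t]^d$. They are
arranged in slabs of length $t$. The \emph{cell} $D$ of a block is obtained by
removing its last $2r$ times and a lateral margin of width $N\sqrt t$. This
removes a fraction $O(1/N)$ of the sites. Let $\psi_D(z):=W_A^z$, where $A$ is
the part of $(0,T]$ that comes after the slab of $D$. We set
\[
\cT_D(\psi):=\sum_{z\in D}\bW_D^z\zeta_z\psi(z),\qquad\xi_D:=\cT_D(1).
\]
The $\xi_D$ are i.i.d.\ and centered: $\xi_D$ is the mass created in $D$ from a
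flat input.

\begin{lemma}\label{cells}
Assume that $M_T\le N^{1/10}$. Let $\varphi$ be constant on blocks and supported
on at most $e^{\ell^2}$ sites of $(0,T]$. Then
\[
\E\Big|\sum_z\varphi(z)\zeta_zW_{(0,T]}^z-\sum_D\varphi_D\cT_D(\psi_D)\Big|^p
\le N^{-1/2}\sum_z|\varphi(z)|^p.
\]
\end{lemma}

\begin{proof}
The contributions of the slabs are backward martingale differences, so it is
enough to treat one slab $I$ with the bound $CN^{-4/5}\sum|\varphi|^p$. By
Corollary \ref{cor}(a) and interpolation between $L^1$ and $L^{p+c/M_T}$, we
have $\|Z_A(z',z)\|_p\le CM_TG(z-z')^{c/M_T}$. This is at most $e^{-N}$ if
$z,z'\in I$ are at spatial distance at least $N\sqrt t$. At most $e^{3\ell^2}$
pairs of sites are involved, so such pairs may be ignored.

Start with the set $A$ made of the cells in $I$ and of the later part of
$(0,T]$. Expand $\sum_{z\in A\cap I}\varphi(z)\zeta_zW_A^z$ in the variables
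$\zeta$, and split each chain of sites at the end of its initial run in a cell.
We obtain $\sum_D\varphi_D\cT_D(\psi_D)$, plus terms with a jump between two
cells of $I$, which we ignore.

Now add the other sites $z$ of $I$ to $A$ one at a time. The increments
\[
\Big(\varphi(z)+\sum_{z'\in A\cap I}\varphi(z')\zeta_{z'}Z_A(z',z)\Big)\,\zeta_z\,W_A^z
\]
are martingale differences with three independent factors. Only the blocks $B$
next to $z$ matter. For each of them, $\sum_{z'\in A\cap B}\zeta_{z'}Z_A(z',z)$
is a subsum of the backward martingale $\bW^z_{A\cap I}-1$. By Fact \ref{bg},
its $p$-th moment is at most $CM_T$. The total error is thus at most
$CM_T^2N^{-1}\sum|\varphi|^p$.
\end{proof}

If $\psi$ is independent of the weights in $D$, the reversed form of \eqref{BI}
gives
\begin{equation}\label{TD}
\E|\cT_D(\psi)|^p\le Ce^{\eps\ell}|B|\Gamma(r,t)\max_{Q\subset D}\E\max_Q|\psi|^p,\qquad
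\E|\xi_D|^p\le Ce^{\eps\ell}|B|\Gamma(t,t).
\end{equation}
Suppose that $\psi$ is space-time harmonic for the walk in the slab of $D$, as
$\psi_D-1$ is. Let $y$ run over the sites that come $r$ steps after the end of
$Q$. Then
\begin{equation}\label{harm}
\max_Q|\psi|\le\sum_y|\psi(y)|\max_{z\in Q}G(y-z),\qquad
\sum_y\max_{z\in Q}G(y-z)\le C.
\end{equation}
These sites $y$ are at least $r$ steps before the end of the slab. Hence
\begin{equation}\label{psi}
\E\max_Q|\psi_D-1|^p\le C\Gamma(r,T)J(r,T).
\end{equation}
The $\cT_D(\psi_D)$ are martingale differences when the slabs are taken
backward. We apply Lemma \ref{cells} to the indicator of an $rN^5$-cube. For
$T\ge rN^5$ with $M_T\le N^{1/10}$, this gives
\begin{equation}\label{RI}
\Gamma(rN^5,T)\le C\E|U_t|^p+C\Gamma(r,t)J(r,T)\,\Gamma(r,T)+N^{-1/4}.
\end{equation}

\subsection{An a priori bound}

\begin{lemma}\label{stab}
Let $\Lambda:=\exp(\log^3\ell)$ and $1/\Lambda\le\bar g\le\ell^{-3/4}$. Assume
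that $V(T_\ell)\ge1/\Lambda$, $M_{T_\ell}\le\Lambda$, and $\E|U_t|^p\le\bar g$
for $T_{\ell-w}\le t\le T_\ell$. Then there is $r$ with
$\ell-w\le\ell(r)\le\ell-w/2$ such that
\[
M_T\le N^{1/10}\quad\text{and}\quad\Gamma(r,T)\le C\bar g\qquad
\text{for }T_\ell\le T\le T_{\ell+3w}.
\]
If $\eps>0$ and $\bar g\le c_3\eps$, where $c_3$ is a small constant, this holds
for all $T\ge T_\ell$.
\end{lemma}

\begin{proof}
Let $r_0$ be the least power of $4$ above $T_{\ell-w}$. Put $r_i:=r_0N^{5i}$ and
$n:=\lceil\log N\rceil$. Consider the disjoint intervals $(r_i,2r_{i+n}]$, for
$i$ a multiple of $n+1$. Below $T_{\ell-3w/4}$ we can form $\ell^{1/6}$
successive groups of $\ell^{1/6}$ such intervals. As $1\le M\le\Lambda$, there
is a group such that $M$ at most doubles from its start to the start of the next
one. By Lemma \ref{scales}(i), the partition function with weights in this group
has $p$-th moment at most $C$. By superadditivity, one of its intervals $I$ has
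$\E(W^0_I)^p-1\le C\ell^{-1/6}$, hence $\E|W^0_I-1|^p\le C\ell^{-1/12}$. By
\eqref{GW}, $\Gamma(r_i,r_{i+1})\le C\ell^{-1/12}$ for $n$ consecutive indices
$i=j-n,\dots,j-1$.

We apply \eqref{RI} at these $n$ scales, with $T=r_{j+1}$. Since $J\le Cn^2$,
the coefficient of $\Gamma(r_i,T)$ is at most $\frac12$. Therefore
\[
\Gamma(r_j,r_{j+1})\le C\bar g+2^{-n}N^{1/5}\le C\bar g.
\]
By induction the same bound holds for all later $j$ with $\ell(r_j)\le\ell-w/2$.
Let $r$ be the last of these $r_j$.

We now argue by induction on $T\ge T_\ell$. Assume that $M_T\le N^{1/10}$. We
have $J(r_i,T)\le Cw$ in the first case of the lemma, and $J(r_i,T)\le C/\eps$
in the second one. So $\bar gJ$ is small, and $n$ applications of \eqref{RI}
give $\Gamma(r,T)\le C\bar g$. By \eqref{GW}, $\E W_{T_\ell,T}^p\le C$. Corollary
\ref{cor}(c) then gives $M_{\lfloor T/C\rfloor}\le C\Lambda$. By
submultiplicativity, $M_{T+1}\le(C\Lambda)^C\le N^{1/10}$.
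\end{proof}

\subsection{Asymptotics for $U_T$}

We prove Proposition \ref{step}. We write $\lap$ and $\widetilde O$ for bounds
that hold up to a factor $(\log\ell)^C$. We first increase $p$ by
$1/(\ell\log^2\ell)$. By Corollary \ref{cor}(a), this multiplies $M_{T_\ell}$ by
at most a constant, and now $|\chi^{(i)}(x)|\lap\ell^{-i}e^{\eps x}$. By
\eqref{sub}, Lemma \ref{stab} applies with $\bar g\lap1/\ell$. By Corollary
\ref{cor}(b) with $k=\lceil\ell\rceil$, it follows that
$\sup_jh_j^p(T)<K_0$ for $T\le T_{\ell+2w}$.

Let $T:=T_{\ell+s}$. We use the cells built on the scale $r$ of Lemma
\ref{stab}, with horizon $2T$. By \eqref{BI} and \eqref{TD},
\[
\E|U_T|^p\lap1/\ell,\qquad\E|\xi_D|^p\lap e^{\eps\ell}|B|/\ell.
\]

\medskip\noindent\emph{Step 1: reduction to single cells and pairs.}
Fix a site $z_D$ in each cell. Sums over $D$ run over the cells whose slab lies
in $(T,2T]$ and for which $z_D=(n,x)$ has $|x|^2\le wn$. We write $D'\succ D$ if
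the slab of $D'$ lies in $(T,2T]$, comes at least $N^7$ slabs after that of $D$,
and $z_{D'}-z_D=(n,x)$ has $|x|^2\le wn$. Put $G_D:=G(z_D)$ and
$G_{DD'}:=G(z_{D'}-z_D)$. These numbers are $e^{-\ell+O(w)}$, and $e^{O(w)}$
cells are involved. By Fact \ref{rw},
\[
e^{\eps\ell}|B|\sum_DG_D^p\le C,\qquad e^{\eps\ell}|B|\sum_{D':D'\succ D}G_{DD'}^p\le Cw.
\]

Call an error negligible if its $L^p$ norm is $O(N^{-c})$. In the first
expansion \eqref{expand} of $U_T$, replace $G$ by $G_D$ on the retained blocks
and by $0$ elsewhere. The error is negligible, by Fact \ref{rw} and the first
bound in \eqref{BI}. By Lemma \ref{cells}, $U_T-\sum_DG_D\cT_D(\psi_D)$ is
negligible.

Let $\widehat\psi_D:=1+\sum_{D'\succ D}G_{DD'}\xi_{D'}$. We claim that
$\E\max_Q|\psi_D-\widehat\psi_D|^p\lap1/\ell$ for every $r$-cube $Q\subset D$.
Define $\psi_D'$ like $\psi_D$, but keep only the weights that come at least
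$N^7$ slabs after $D$. There are three errors.
\begin{itemize}
\item The difference $\psi_D-\psi_D'$ is the part of the first sum in
\eqref{expand} which comes from the intermediate slabs. By \eqref{harm} and the
second bound in \eqref{BI}, it contributes $C\bar g\log N\lap1/\ell$.
\item The maximum of $|\psi_D'-\psi_D'(z_D)|$ on $Q$ is negligible, by
\eqref{harm}, Fact \ref{rw} and the first bound in \eqref{BI}.
\item As for $U_T$, we have
$\psi_D'(z_D)=1+\sum_{D'\succ D}G_{DD'}\cT_{D'}(\psi_{D'})$ up to a negligible
error. By \eqref{TD} and \eqref{psi}, replacing $\psi_{D'}$ by $1$ costs
$C(w\bar g)^2\lap1/\ell$.
\end{itemize}
This proves the claim. By \eqref{TD} and the von Bahr--Esseen inequality,
\begin{equation}\label{two}
\E\Big|U_T-\sum_DG_D\xi_D-\sum_{D'\succ D}G_DG_{DD'}\xi_D\xi_{D'}\Big|^p\lap\ell^{-2}.
\end{equation}

\medskip\noindent\emph{Step 2: the second barrier.}
Let $u:=e^{\ell+Kw}$, where $K$ is a large constant. Call a cell \emph{high} if
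$|\xi_D|>u$. Write $\xi_D^+:=\xi_D1_{\{|\xi_D|>u\}}$ and $\xi_D^-:=\xi_D-\xi_D^+$.
Since $\E|\xi_D|^p\le e^{p\ell}$,
\begin{equation}\label{rare}
\P(D\text{ is high})\le e^{-Kw},\qquad|\E\xi_D^\pm|\le e^{\ell-(p-1)Kw}.
\end{equation}
Let $\Phi(x):=\min(|x|^p,u^{p-b}|x|^b)$. We split the square function of $\xi_D$
into $t$-cubes and argue as for \eqref{GW}. This gives
$\E\Phi(\xi_D)\le C|B|t^{-\theta q}\,\E\Phi(t^\theta U_t)$. We have
$v_j^p(t)\le CV(t)$ for all $j$, and $\log(u/t^\theta)=O(w)$. With
$\varsigma:=\frac34(q-1)\le\frac12$, it follows that
\begin{equation}\label{low}
\E|\xi_D^-|^p\le Ce^{\eps\ell}|B|\big(V(t)^{p/2}+wV(t)\big)
\lap e^{\eps\ell}|B|\ell^{-1-\varsigma}.
\end{equation}

By \eqref{rare}, centering the $\xi^\pm_D$ is negligible when $K$ is large. So
two applications of the von Bahr--Esseen inequality show that the part of the
double sum in \eqref{two} which contains a factor $\xi^-$ has $p$-th moment
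$\lap\ell^{-3/2-\varsigma}$. We discard it. We then multiply each remaining term
by the indicator that no cell involved, other than those in this term, is high.
By independence and \eqref{rare}, this is negligible too. We obtain
\begin{equation}\label{hat}
\E|U_T-\widehat U|^p\lap\ell^{-3/2-\varsigma},\qquad
\widehat U:=\begin{cases}
\sum_DG_D\xi_D^-&\text{if no cell is high,}\\
G_D\xi_D&\text{if only $D$ is high,}\\
G_DG_{DD'}\xi_D\xi_{D'}&\text{if only $D$ and $D'\succ D$ are high,}\\
0&\text{otherwise.}\end{cases}
\end{equation}

\medskip\noindent\emph{Step 3: first moments.}
Let $\Psi(x):=|x|^q\chi(\log|x|)$ for $|x|>1$, and $\Psi(x):=\chi(0)|x|^p$
otherwise. Then $|\Psi'(x)|\lap|x|^{p-1}$. By H\"older's inequality and
\eqref{hat},
\[
|\E\Psi(U_T)-\E\Psi(\widehat U)|\lap\ell^{-1-(1/2+\varsigma)/q}=\ell^{-3/2-1/(2d+4)}.
\]
In the first case of \eqref{hat} we have $|\widehat U|\le e^{O(w)}$. Since
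$\chi(0)=0$, this gives $|\Psi(\widehat U)|\lap(w/\ell)|\widehat U|^p$. By
\eqref{low}, this case contributes $\widetilde O(\ell^{-3/2-\varsigma})$. For
the other cases, define a measure $m$, which does not depend on $s$, by
\[
\la m,\chi\ra:=\frac{2c_G}{\theta|B|}\E\big[|\xi_D|^q\chi(\log|\xi_D|-\ell);D\text{ is high}\big].
\]
It satisfies $\la m,e^{\eps x}\ra\lap1/\ell$. Put $s_0:=\ell-\ell(t)\in[0,w]$.
By Fact \ref{rw}, $\log G_D=-\ell-s+O(1+|x|^2/T)$ for $z_D=(n,x)$, and
\[
|B|\sum_DG_D^q=c_G\log2+O(N^{-c}),\qquad
|B|^2\sum_{D'\succ D}G_D^qG_{DD'}^q=c_G^2\log2\,\frac{s+s_0}\theta+O(\log N).
\]
We expand $\chi$ to first order for single cells, and to order zero for pairs.
The errors are $\widetilde O(\ell^{-2})$. Hence
\begin{equation}\label{eqm}
\la\mu_{\ell+s},\chi\ra=\la m,\chi\ra-s\la m,\chi'\ra+\frac{s+s_0}2\la m*m,\chi\ra
+O(\ell^{-3/2-\eta}).
\end{equation}

Next let $\chi_1$ satisfy $|\chi_1|+\ell|\chi_1'|\le e^{\eps x}$, with
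$\chi_1(0)$ arbitrary. We repeat the computation with $s=0$, expanding to order
zero. The first case of \eqref{hat} now contributes
$\widetilde O(\ell^{-1-\varsigma})$, and so does the event $|U_T|\le1$, by
regularity. Thus $|\la\mu_\ell-m,\chi_1\ra|\lap\ell^{-1-\varsigma}$. We apply
this to multiples of $\chi'$ and of $x\mapsto\la m+\mu_\ell,\chi(x+\cdot)\ra$.
It allows us to replace $m$ by $\mu_\ell$ in the difference between \eqref{eqm}
at $s$ and at $0$. This proves \eqref{RG}.

\medskip\noindent\emph{Step 4: proof of \eqref{mom}.}
We return to the original $p$. The upper bounds on $g_k^p$ follow from
$v_j^p\le CV2^{-j/a_p}$. By Corollary \ref{cor}(c),
\[
cV(T)a_p(T)^2\le\sum_jjv_j^p(C_2T)\le Cg_1^p(\ell(C_2T))+C\E|U_{C_2T}|^p.
\]
By \eqref{RG}, $g_1^p$ varies by $\widetilde O(\ell^{-1/2})$ on
$[\ell,\ell+2w]$. So $g_1^p(\ell+s)\ge cV(T)a_p(T)^2-\widetilde O(\ell^{-1/2})$.
At $s=0$, regularity shows that $g_1^p\ge(\log\ell)^{-C}$. This remains true on
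the whole interval, so the error can be absorbed. The lower bounds for
$k=0,2,3$ follow from $(g_k^p)^2\le g^p_{k-1}g^p_{k+1}$. \qed

\section{The differential equation}\label{sec_eq}

\subsection{Solutions of the limit equation}

For $\tau\in\R$, let
\[
y_\tau(s):=\sqrt\tau\cot(\sqrt\tau\,s/2),\qquad\nu_\tau(s):=y_\tau(s)^2+\tau.
\]
This means $y_0(s)=2/s$, and $y_\tau(s)=\sqrt{|\tau|}\coth(\sqrt{|\tau|}\,s/2)$
for $\tau<0$. The function $y_\tau$ is decreasing. It is defined for all $s>0$
if $\tau\le0$, and tends to $-\infty$ at time $2\pi/\sqrt\tau$ if $\tau>0$.

\begin{lemma}\label{rigid}
Let $(m_s)_{0<s\le s_1}$ be measures on $(0,\infty)$ with densities at most
$Ks^{-2}e^{(K-c/s)x}$. Assume that their moments satisfy $g_k(s)\asymp s^{k-1}$
as $s\to0$, for $0\le k\le3$. Put $g(\gamma,s):=\la m_s,e^{\gamma x}\ra$, and
assume that for all sufficiently negative $\gamma,\gamma'$, in integrated form,
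\begin{equation}\label{weak}
\partial_s\big(g(\gamma,s)-g(\gamma',s)\big)=
\big[\tfrac12g^2-\gamma g\big](\gamma,s)-\big[\tfrac12g^2-\gamma g\big](\gamma',s).
\end{equation}
Then $m_s(dx)=\nu_\tau(s)e^{-y_\tau(s)x}dx$ for some $\tau\in\R$.
\end{lemma}

\begin{proof}
In this proof constants depend on the family $(m_s)$. Let $\gamma'\to-\infty$.
Then $g(\gamma',s)\to0$, and $-\gamma'g(\gamma',\cdot)$ has a weak limit point
$\nu$ with $0\le\nu(s)\le Ks^{-2}$. Hence
\begin{equation}\label{ric}
\partial_sg=\tfrac12g^2-\gamma g-\nu(s).
\end{equation}
By analyticity this holds whenever $\operatorname{Re}\gamma<c/s-K$. For small
$s$ we differentiate at $\gamma=0$, and get $g_1'=g_0(g_1-1)$ and
$g_3'=g_0g_3+3(g_1-1)g_2$. The first equation shows that $g_1-1=O(s^c)$. The
second one then shows that
$\psi_0(s):=\exp(\frac12\int_s^{s_0}g_0)\asymp1/s$, for a small fixed $s_0$.

For $s\le s_0$ and $|\gamma|s\le c'$, with $c'$ small, we have
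$|g(\gamma,s)-g_0(s)|\le C|\gamma|$. In this range we define
\[
\psi(\gamma,s):=\psi_0(s)\exp\Big(-\frac12\int_0^s\big(g(\gamma,\cdot)-g_0\big)\Big).
\]
Then $\psi'=-\frac12g\psi$, where primes denote derivatives in $s$, and
\eqref{ric} becomes
\begin{equation}\label{lin}
\psi''+\gamma\psi'=\tfrac12\nu\psi.
\end{equation}
This linear equation extends $\psi$ to all $s\le s_1$, as an entire function of
$\gamma$.

Let $|\gamma|$ be large and $s_\gamma:=c'/|\gamma|$. At time $s_\gamma$ we have
$|\psi|\le C|\gamma|$ and $|\psi'|\le C|\gamma|^2$. With
$k(s):=(1-e^{-\gamma s})/\gamma$,
\[
\psi(s)=\psi(s_\gamma)+\psi'(s_\gamma)k(s-s_\gamma)
+\frac12\int_{s_\gamma}^sk(s-s')\nu(s')\psi(s')\,ds'.
\]
If $\operatorname{Re}\gamma\ge-K$, then $|k|\le C/|\gamma|$, and Gronwall's
lemma gives $|\psi(\gamma,s)|\le C|\gamma|$. If $\operatorname{Re}\gamma<-K$,
then $\psi'=-\frac12g\psi$ holds up to $s_1$, with $|g|\le C/s$. So
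$|\psi(\gamma,s)|\le C|\gamma|^C$. By Liouville's theorem $\psi$ is a polynomial
in $\gamma$, and the first bound shows that its degree is at most one.

Write $\psi=\psi_1(s)-\gamma\psi_2(s)$. Equation \eqref{lin} gives $\psi_2'=0$,
$\psi_1'=-\frac12\nu\psi_2$ and $\psi_1''=\frac12\nu\psi_1$. We have
$\psi_2\ne0$, since otherwise $g=0$. So $y:=\psi_1/\psi_2$ satisfies
$y'=-\nu/2$, $y''=-yy'$ and $y(0+)=+\infty$. Thus $y'=-\frac12(y^2+\tau)$ for
some $\tau$, which means that $y=y_\tau$. Finally
$g=-2\psi'/\psi=\nu_\tau/(y_\tau-\gamma)$.
\end{proof}

\subsection{The critical point}

We now write $a:=a_q$, $g_k:=g_k^q$ and $\Delta:=g_1-1$.

\begin{lemma}\label{crit}
At $\beta=\beta_c$, for $\ell=\ell(t)$ large, we have
$c\ell/\log\ell\le a(t)\le C\ell$, $M_t(q)\asymp a(t)$ and $V(t)\asymp a(t)^{-2}$.
In particular $(\ell,q)$ is regular for all large $\ell$.
\end{lemma}

\begin{proof}
Since $\f(\beta_c)=0$, \eqref{hbig} and Corollary \ref{cor}(b) give
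$M_t(q)\asymp a(t)$. The hypothesis of Lemma \ref{crude} is open in $\beta$, so
it fails at $\beta_c$. Hence $a(t)\ge c\ell/\log\ell$. Lemma \ref{lower} gives
$Va^2<K_2$. By Lemma \ref{scales}(ii),
\begin{equation}\label{Vup}
V(T)\ge cV(t)\quad\text{if }T\ge C_2t\text{ and }\ell(T)-\ell(t)<a(t).
\end{equation}
Using this $O(\log^2\ell)$ times, we get $V(t)\ge e^{-C\log^2\ell}$, and so
$a(t)\le e^{C\log^2\ell}$.

Suppose that $V(T)a(T)^2\le\epsilon$ for a large $T$. Take $p:=q+1/(8a(T))$ and
$\ell:=\ell(T/(2C_2))$. By \eqref{Vup}, \eqref{sub} and Corollary \ref{cor}(a),
Lemma \ref{stab} applies with $\bar g=C\sqrt\epsilon/a(T)$. If $\epsilon$ is a
small enough constant, it shows that $M_t(p)$ is bounded in $t$, which is false.
So $V\asymp a^{-2}$.

Finally, define $t_{k+1}:=T_{\ell(t_k)+a(t_k)/2}$ from a large $t_0$. By
\eqref{Vup}, $a(t_{k+1})\le Ca(t_k)$. For $t_{k+1}\le t\le t_{k+2}$, this gives
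$a(t)\le Ca(t_k)\le C\ell(t)$.
\end{proof}

Consider the grid $\ell_{i+1}=\ell_i+w_i$, where $w_i:=\sqrt{\ell_i}$. An index
$i$ means evaluation at $\ell_i$. If $(\ell_i,q)$ is regular, \eqref{RG} gives
\begin{equation}\label{flow}
\begin{aligned}
\Delta_{i+1}&=(1+w_ig_{0,i})\Delta_i+O(w_i\ell_i^{-1-\eta}),\\
g_{3,i+1}&=(1+w_ig_{0,i})g_{3,i}+3w_i\Delta_ig_{2,i}+O(w_i\ell_i^{1-\eta}).
\end{aligned}
\end{equation}
Let $\Pi_{j,i}:=\prod_{j\le k<i}(1+w_kg_{0,k})$. Over a range of regular points,
\begin{equation}\label{Del}
\Delta_i=\Pi_{j,i}\big(\Delta_j+O(\ell_j^{-\eta})\big).
\end{equation}
At $\beta_c$, Lemma \ref{crit} and \eqref{mom} show that $\Delta$ is bounded and
$g_0\ge c/\ell$. So $\Pi_{j,i}\to\infty$ as $i\to\infty$, and \eqref{Del} forces
$\Delta_j=O(\ell_j^{-\eta})$.

Fix a small constant $\Delta_*$. At a regular point where
$|\Delta_i|\le\Delta_*$, \eqref{mom} and \eqref{flow} give
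$g_{3,i+1}-g_{3,i}\asymp w_i\sqrt{g_{3,i}}$. Thus $\sqrt{g_3}$ increases by an
amount $\asymp w_i$. At $\beta_c$ we deduce that $g_3\asymp\ell^2$, and then
\begin{equation}\label{good}
g_k\asymp\ell^{k-1}\quad(0\le k\le3),\qquad M(q)\asymp a\asymp\ell,\qquad V\asymp\ell^{-2}.
\end{equation}

\subsection{Dependence on the temperature}

Let $\bar g_3$ denote $g_3$ at $\beta_c$.

\begin{lemma}\label{linear}
There are $A\in(0,\infty)$ and $c_4>0$ with the following property. For large
$\ell$ and $|\beta-\beta_c|\le c_4\ell^{-2}$, the pair $(\ell,q)$ is regular,
\eqref{good} holds, and as $\ell\to\infty$,
\[
\Delta(\ell)=(A+o(1))\,\bar g_3(\ell)(\beta-\beta_c)
+O\big((\beta-\beta_c)^2\ell^4+\ell^{-\eta}\big).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{step}, it is enough to treat grid points. We use the
parameter $\delta=\beta-\beta_c+O((\beta-\beta_c)^2)$ and the function $\Phi_*$
of Lemma \ref{convex}. With $T=T_{\ell_i}$, put
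\[
\cG_i(\delta):=c_*\E\Phi_*(W^\beta_{T,2T})-c_*\E\Phi_*(W^{\beta_c}_{T,2T}).
\]
This function is convex and increasing. By \eqref{Phi}, we have
$\cG_i=\Delta_i+O(\ell_i^{-\eta})$ at regular points.

\emph{The window.} Fix a large $i_0$. By continuity, there is $\delta_0>0$ such
that regularity and \eqref{good} hold at $\ell_{i_0}$ for $|\delta|\le\delta_0$.
Consider the decreasing intervals
\[
\cW_i:=\{|\delta|\le\delta_0:\ |\cG_j(\delta)|\le\Delta_*/2\text{ for }i_0\le j\le i\}.
\]
For $\delta\in\cW_i$, the argument leading to \eqref{good} shows by induction
that regularity and \eqref{good} hold up to $\ell_{i+1}$. Hence, for
$j\le i$, we have $\Pi_{j,i}\ge(\ell_i/\ell_j)^c$ and
$|\Delta_j|\le|\Delta_i|(\ell_j/\ell_i)^c+C\ell_j^{-\eta}$. By \eqref{flow},
\begin{equation}\label{Pi}
\Pi_{j,i}=\frac{g_{3,i}}{g_{3,j}}\exp\big(O(|\Delta_i|+\ell_j^{-\eta})\big)
\asymp\frac{\ell_i^2}{\ell_j^2}.
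\end{equation}
If $\delta$ belongs to all the $\cW_i$, then $\cG_i(\delta)\to0$ by \eqref{Del}.
But $|\cG_i(\delta)|\ge c|\delta|$ by Lemma \ref{convex}, since $g_1\to1$ at
$\beta_c$. So the $\cW_i$ shrink to $\{0\}$. For large $i$, at each endpoint of
$\cW_i$ some $|\cG_j|$ equals $\Delta_*/2$, and then $|\cG_i|\ge\Delta_*/4$ by
\eqref{Del}. We can therefore define $\delta_i^\pm\in\cW_i$ and $A_i^\pm>0$ by
\[
\cG_i(\delta_i^\pm)=\pm\ell_i^{-\eta/2}=A_i^\pm\,\bar g_{3,i}\,\delta_i^\pm.
\]

\emph{The two slopes converge.} For $R\ge1$ let $\Psi_R(x):=|x|^q(\log|x|-R)_+$,
a convex function. Under \eqref{good},
\[
g_1/c_*=\E\Psi_R(U)+R\,\E|U|^q+O(R\ell^{-q}+R^2\ell^{-2}),\qquad
g_0/c_*=\E|U|^q+O(\ell^{-q}).
\]
Both expectations are nondecreasing in $\beta$. Take $R=\ell^{1-\eta/4}$. If
$|\Delta|\le C\ell^{-\eta/2}$, we find that $g_0$ is within
$C\ell^{-1-\eta/4}$ of its value at $\beta_c$.

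Let $2\ell_j\le\ell_i\le5\ell_j$. By the last bound, $\Pi_{j,i}$ at
$\delta_i^\pm$ is within a factor $1+O(\ell_j^{-\eta/4})$ of its value at
$\beta_c$. So \eqref{Del} and \eqref{Pi} give
\[
\cG_j(\delta_i^\pm)=A_i^\pm\,\bar g_{3,j}\,\delta_i^\pm\,\big(1+O(\ell_j^{-\eta/4})\big),
\qquad|\cG_j(\delta_i^\pm)|<\ell_j^{-\eta/2}.
\]
Hence $|\delta_i^\pm|<|\delta_j^\pm|$. By convexity,
\[
A_i^+\le A_j^+(1+C\ell_j^{-\eta/4}),\qquad A_i^-\ge A_j^-(1-C\ell_j^{-\eta/4}),
\qquad A_i^-\le A_i^+.
\]
The errors are summable along geometric sequences. So $A_i^\pm\to A^\pm$, with
$0<A^-\le A^+<\infty$. In particular $|\delta_i^\pm|\asymp\ell_i^{-2-\eta/2}$.

\emph{The two slopes agree.} For small $\delta\ne0$, choose $j$ with
$\delta\in[\delta_j^-,\delta_j^+]$ and $|\delta|\asymp\ell_j^{-2-\eta/2}$. By
\eqref{Del} and \eqref{Pi}, $|\cG_i(\delta)|\le C|\delta|\ell_i^2$ for $i>j$, as
long as $\delta\in\cW_{i-1}$. Therefore $\cW_i$ contains
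$[-c\ell_i^{-2},c\ell_i^{-2}]$. On this interval $|\cG_i|\le1$, and by Lemma
\ref{convex} the derivative $\cG_i''$ is comparable to a nondecreasing function.
It follows that $\cG_i''\le C\ell_i^4$ for $|\delta|\le\frac c2\ell_i^{-2}$.
Thus $A_i^\pm=\cG_i'(0)/\bar g_{3,i}+O(\ell_i^{-\eta/2})$, so that $A^+=A^-=:A$.
Taylor's formula ends the proof.
\end{proof}

\subsection{The scaling limit}

We define $\kappa:=\sqrt{6A}$.

\begin{proposition}\label{limit}
Let $L\to\infty$ and $\kappa^2L^2(\beta-\beta_c)\to\tau\in\R$. Fix $s>0$, with
$s<2\pi/\sqrt\tau$ if $\tau>0$. Let $T:=T_{sL}$, $\gamma\in\R$ and
$p:=q+\gamma/L$.

(i) If $\gamma<y_\tau(s)$, then $(sL,p)$ is eventually regular. For
$0\le k\le3$, and $\ell\le sL$ with $\ell/L\to s$,
\[
L^{1-k}g_k^p(\ell)\to\frac{k!\,\nu_\tau(s)}{(y_\tau(s)-\gamma)^{k+1}}.
\]
Eventually $L^2V(T)\asymp\nu_\tau(s)$, with constants independent of $s$ and $\tau$.

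(ii) If $\gamma>y_\tau(s)$, then $\sup_jh_j^p(T)\to\infty$.
\end{proposition}

\begin{proof}
(i) Define $m_{s'}^L$ by $\la m_{s'}^L,\chi\ra:=L\la\mu_{s'L},\chi(\cdot/L)\ra$.
If $s_0<s$ is small, Lemma \ref{linear} applies for $\ell\le s_0L$, and
$(s_0L,p)$ is regular by Corollary \ref{cor}(a). Let $R$ be large. Let $s_L$ be
the first $s'\in[s_0,s]$ at which $g_1^p(s'L)$ or $g_2^p(s'L)/L$ leaves
$[1/R,R]$, and $s_L:=s$ if there is none. By \eqref{mom},
\begin{equation}\label{inv}
M(p)\asymp a_p\asymp g_2^p/g_1^p,\qquad V\asymp(g_1^p)^3/(g_2^p)^2.
\end{equation}
So regularity propagates, in steps of length $\sqrt\ell$, up to $s_LL$.

We have $\mu_\ell([j,j+1])\le Cv_j^q$, and $v_j^p\le CV2^{-j/a_p}$ at regular
pairs. So the limit points of $m^L_{s'}$ satisfy the density bound of Lemma
\ref{rigid}, and the functions $x^ke^{\gamma x}$ are uniformly integrable. We
sum \eqref{RG} over the steps, taking for $\chi$ a difference of two rapidly
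decreasing exponentials in $x/L$. After rescaling, the total error is
$O(L^{-\eta})$ on compact sets of positive times. Together with the density
bound, this shows that the Laplace transforms are asymptotically equicontinuous
in time. Along a subsequence, $s_L\to s_1$ and $m^L_{s'\wedge s_L}$ converges,
locally uniformly in $s'>0$, to a solution of \eqref{weak} on $(0,s_1]$. By
\eqref{good} and Lemma \ref{rigid}, this solution has density
$\nu_{\tau'}e^{-y_{\tau'}x}$ for some $\tau'$.

For this solution, $g_1-1=\tau'/y_{\tau'}^2=\frac14\tau's'^2+O(s'^4)$ as
$s'\to0$. When $\beta=\beta_c$ we must have $\tau'=0$, whence
$\bar g_3(\ell)\sim\frac32\ell^2$. In general, Lemma \ref{linear} now gives
$g_1-1=\frac32A\tau\kappa^{-2}s'^2+O(s'^4)$. Hence $\tau'=\tau$. If $R$ was
chosen large in terms of this explicit solution, no exit occurs, and eventually
$s_L=s$. The limit does not depend on the subsequence. The estimate on $V$
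follows from \eqref{inv}.

(ii) Suppose that $\sup_jh_j^p(T)$ stays bounded along a subsequence. By
\eqref{sub} and (i), $v_j^p(T)=O(L^{-2})$ uniformly in $j$. Then
$e^{(\gamma-y_\tau(s))x}$ would be bounded in $x$, which is false.
\end{proof}

\section{The critical constant}\label{sec_const}

We take $L:=1/(\kappa\sqrt\delta)$. The cases $\beta=\beta_c\pm\delta$ then
correspond to $\tau=\pm1$, with $y_1(s)=\cot(s/2)$ and $y_{-1}(s)=\coth(s/2)$.
For $T=T_{sL}$ we have $\log T\sim2sL/d$.

\subsection{Upper bound}

Let $\beta=\beta_c+\delta$, $s<2\pi$, $\gamma<\cot(s/2)$ and $p=q+\gamma/L$. By
Proposition \ref{limit}(i), $(sL,p)$ is regular. Lemma \ref{upper} gives
$\log|\f|\le-2sL/d+O(\log L)$. Letting $s\uparrow2\pi$,
\[
\limsup L^{-1}\log|\f(\beta_c+\delta)|\le-4\pi/d.
\]
Moreover $\sup_jh_j^p(T)<K_0$ and $p\to q$, so $M_T(p')$ stays bounded for each
fixed $p'<q$. For $\delta=\alpha/\log^2n$ we have
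$\ell(n)/L=2\pi\sqrt{\alpha/\alpha_c}$. This proves the first half of
Proposition \ref{window}.

\subsection{Lower bound}

Let $\pi<s<2\pi$, so that $y_1(s)<0$, and keep $\gamma<y_1(s)$. Put
$a':=\lceil(K_2/V(T))^{1/2}\rceil$. By Proposition \ref{limit}(i),
$a'\asymp L\sin(s/2)$. If $a_q(T)\le a'$, then Corollary \ref{cor}(a) gives
$\sup_jh_j^q(T)\le K_0e^{|\gamma|a'/L}$, which is bounded. By Proposition
\ref{limit}(ii), applied with $\gamma=0$, this is impossible for large $L$. So
Lemma \ref{lower} applies, and $\ell(n_*)\le sL+CL\sin(s/2)$. Letting
$s\uparrow2\pi$,
\[
\limsup L^{-1}\log n_*\le4\pi/d.
\]
Since $|\f|\ge2/n_*$, the asymptotics of $\f$ in Theorem \ref{main} follow. If
$\delta=\alpha/\log^2n$ with $\alpha>\alpha_c$, then $n/n_*\to\infty$. As
$\sqrt{W_k}$ is a supermartingale, $\E\sqrt{W_n}\to0$. This completes the proof
of Proposition \ref{window}.

\subsection{The moments}

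Let $p=q+\gamma/L$ and $\tau=\pm1$. If $\gamma<y_\tau(s)$, then
$F(p,\beta)\le T^{-1}\log M_T(p)\le CT^{-1}\log L$. If $\gamma>y_\tau(s)$, then
Proposition \ref{limit}(ii) and Corollary \ref{cor}(b) give $F(p,\beta)\ge c/T$.
For $\tau=1$, the two cases are separated by $s=2\operatorname{arccot}\gamma$.
This proves Proposition \ref{lyap}.

Finally let $\beta=\beta_c-\delta$. As $s\to\infty$, $y_{-1}(s)$ decreases to
$1$ and $\nu_{-1}(s)\to0$. If $\gamma>1$, we take $s$ large and get
$F(p,\beta)>0$, so that $p^*\le p$. If $0<\gamma<1$, then Proposition
\ref{limit}(i) gives, for $\ell=sL$, $T_{\ell-w}\le t\le T_\ell$ and large $L$,
\[
\E|U_t|^p\le\frac{C\nu_{-1}(s)}{(1-\gamma)L}.
\]
For $s$ large this is at most $c_3\gamma/L$. The last assertion of Lemma
\ref{stab} then shows that $M_T(p)$ is bounded in $T$, so that $p^*\ge p$. Hence
$L(p^*(\beta_c-\delta)-q)\to1$, and Theorem \ref{main} is proved. \qed

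\appendix
\section{Convexity in the temperature}\label{app}

Let $y_*$ be a large constant and $\vartheta(y):=q(q-1)(y+y_*)^{q-2}\log(y+y_*)$
for $y\ge0$. Define $\Phi_*$ by $\Phi_*''=\vartheta$ and
$\Phi_*(1)=\Phi_*'(1)=0$. Then
\begin{equation}\label{Phi}
\big|\Phi_*(1+x)-|x|^q\log_+|x|\big|\le C|x|^q\qquad(x\ge-1).
\end{equation}

\begin{lemma}\label{convex}
There is $C_3$ with the following property. Put
$\delta:=(1-e^{-C_3(\beta-\beta_c)})/C_3$ and $\cG(\delta):=\E\Phi_*(W_{r,t})$.
Then $\cG'\ge c\,\cG$, and $\cG''$ is comparable to a nonnegative nondecreasing
function of $\delta$. The constants do not depend on $r$ and $t$.
\end{lemma}

\begin{proof}
Write $Y:=W_{r,t}$. For $z,z'\in(r,t]$, let $Y_z$ and $Y_{zz'}$ be the
contributions of the paths through $z$, and through both $z$ and $z'$. Set
\[
R_1:=\sum_z\E[\vartheta(Y)Y_z^2]\le R_2:=\sum_{z,z'}\E[\vartheta(Y)Y_{zz'}^2].
\]
Since $1<q<2$, for large $y_*$ we have
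$(2+c)\vartheta'^2\le\vartheta\vartheta''\asymp\vartheta^2/(y+y_*)^2$. Hence
$1/\vartheta$ is concave and $(y,x)\mapsto\vartheta(y)x^2$ is convex. In
particular $R_2$ is nondecreasing in $\beta$.

For a single weight $X$, let $\dot X:=X(\omega-\lambda'(\beta))$ and $\ddot X$
be its derivatives in $\beta$. Both are centered. So
\begin{equation}\label{kernel}
\partial_\beta\E\psi(X)=\int_0^\infty\psi''(x)k(x)\,dx,\qquad k(x):=\E[\dot X;X>x]\ge0,
\end{equation}
and $\partial_\beta^2\E\psi(X)=\E[\psi''(X)\dot X^2+(\psi'(X)-\psi'(1))\ddot X]$.
The kernel $k$ is nonzero and has moments of all real orders.

Multiplying one weight by $x$ multiplies $Y+y_*$, $\vartheta(Y)$ and the partial
derivatives of $Y$ by factors between $\min(x,1/x)$ and $\max(x,1/x)$. So the
expectation of a product of powers of these quantities changes only by a bounded
factor when one or two weights are set to $1$, or integrated against $k$.

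Give each site its own parameter $\beta_z$. By the above, the first derivative
of $\cG$ in $\beta_z$ is comparable to $\E[\vartheta(Y)Y_z^2]$. The second one
is $O(\E[\vartheta(Y)Y_z^2])$. For $z\ne z'$, write $\partial,\partial'$ for the
derivatives in $X_z,X_{z'}$. As $Y$ is affine in each weight,
\begin{align*}
\partial^2\partial'^2\Phi_*(Y)
&=\vartheta''(\partial Y\partial'Y)^2+4\vartheta'\,\partial Y\,\partial'Y\,\partial\partial'Y
+2\vartheta(\partial\partial'Y)^2\\
&\asymp\vartheta(Y)\Big((\partial\partial'Y)^2+\frac{(\partial Y\partial'Y)^2}{(Y+y_*)^2}\Big).
\end{align*}
The Cauchy--Schwarz inequality for the overlap of two polymer paths reads
$(\sum_zY_z^2)^2\le Y^2\sum_{z,z'}Y_{zz'}^2$. So the sum of the mixed
derivatives of $\cG$ lies between $c(R_2-R_1)$ and $CR_2$. For large $C_3$ we
obtain $\partial_\beta^2\cG+C_3\partial_\beta\cG\asymp R_2$, that is,
$\cG''\asymp R_2$.

Since $1/\vartheta$ is concave, the $\Phi_*$-entropy is subadditive \cite{LO}.
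With $\E_z$ the expectation over $X_z$, this gives
$\cG\le\sum_z\E[\Phi_*(Y)-\Phi_*(\E_zY)]\le CR_1\le C\cG'$.
\end{proof}

\end{document}
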